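\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newcommand{\T}{\mathcal T}
\newcommand{\HH}{\mathbf H}
\newcommand{\hd}{\hat d}
\newcommand{\hB}{\hat B}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Most Riemann surfaces have no classical Schottky uniformization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed Riemann surface of large genus $g$, chosen at random with respect to Weil--Petersson volume, is not uniformized by any classical Schottky group. The obstruction comes from the geometry of the hyperbolic handlebody. With probability tending to one, every Schottky group that uniformizes the surface has convex core volume and renormalized volume at least $cg\log g$, and a limit set of dimension at least $2-C/\log g$. The method also shows that the Weil--Petersson diameter of moduli space has order $\sqrt g\log g$.
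\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that round circles do not suffice for the Schottky uniformization of closed Riemann surfaces. Take $2g$ Jordan curves bounding disjoint closed discs on the sphere. A \emph{Schottky group} is generated by $g$ M\"obius maps that pair these curves, each carrying the outside of one curve onto the inside of its partner. The group is \emph{classical} if, for some choice of generators, the curves can be taken to be circles. By Koebe's retrosection theorem, every closed Riemann surface of genus $g\ge2$ is the quotient $\Omega/\Gamma$ of the regular set of a Schottky group, in infinitely many ways. Marden \cite{Mar} showed that nonclassical groups exist. It is a long-standing question whether at least one of the groups uniformizing a given surface is always classical (see \cite{Bers,HM}). We prove that in large genus the answer is no for most surfaces.

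Our starting point is the work of Keen and Series \cite{KS}. They observed how hard it is to relate the Riemann surface $\Omega/\Gamma$ directly to the parameters of $\Gamma$, and studied instead the convex core of $\HH^3/\Gamma$ and its pleated boundary. That side of the subject is now well understood: the boundary of the convex core determines a convex cocompact group \cite{DS}. Much less is known about what the Riemann surface, without a marking, forces on the group. We approach this question, too, through the convex core.

We show that, outside a subset of moduli space whose share of the Weil--Petersson volume tends to zero, \emph{every} Schottky uniformization has a convex core of volume at least $cg\log g$. The boundary of the core has area only $4\pi(g-1)$, so the limit set has Hausdorff dimension close to $2$. By a theorem of Doyle \cite{Doyle}, such a group is not classical. The same lower bound holds for the renormalized volume. Hence most surfaces have no Schottky filling of negative renormalized volume, which answers the question studied in \cite{CGS}. The precise statement is Theorem~4. It is incompatible with the assertion of the preprint \cite{Hou} that every closed surface is uniformized by a Schottky group of dimension less than one.

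The proof has two parts. In \S\S2--3 we take a surface apart by deforming it and cutting off handles. The total amount of deformation, measured in an $L^1$ sense, is at most ten times the renormalized volume plus a multiple of $g$. In \S4 we show that the surfaces that can be taken apart cheaply fill a volume of roughly $g^g$ at most, whereas moduli space has volume roughly $g^{2g}$.

The first part is in the spirit of Brock's comparison of volume with Weil--Petersson distance \cite{Brock}. The idea of descending along renormalized volume, and of restarting the descent when a curve pinches, is due to Bridgeman, Brock and Bromberg \cite{BBB,BBB2}. Here the boundary is compressible and the constants must not depend on the genus, so we use a different metric and a different argument at the cusps. The second part adapts the encoding method of Sleator, Tarjan and Thurston \cite{STT}. The comparison of $g^g$ with $g^{2g}$ was used for pants decompositions by Guth, Parlier and Young \cite{GPY}.

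Throughout, $c$ and $C$ denote positive universal constants that may change from line to line, and $C(s)$ depends only on $s$. The modulus of $\{r<|z|<R\}$ is $\frac1{2\pi}\log(R/r)$.

\section{Descent}

Let $\T$ be the Teichm\"uller space of the boundary of a handlebody of genus $g\ge2$. Each $X\in\T$ is $\Omega/\Gamma$ for a Schottky group $\Gamma$ that depends holomorphically on $X$. A \emph{meridian} is an essential simple closed curve that is trivial in $\Gamma$. Lengths $\ell$, the injectivity radius $\inj$ and the area $dA$ refer to the hyperbolic metric $\rho^2|dz|^2$ of $X$. For a holomorphic quadratic differential $\phi$ put $\|\phi\|_\infty=\sup|\phi|/\rho^2$.

Let $q$ be the Schwarzian derivative of the universal covering map from the disc to $\Omega$, regarded as a quadratic differential on $X$. This map is not injective, so Nehari's univalence criterion gives
\begin{equation}\label{nehari}
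\|q\|_\infty>1/2\quad\text{at every point of }\T .
\end{equation}

We recall the renormalized volume \cite{KrS,BBB}. Let $h$ be a smooth conformal metric on $X$. For large $t$, the Epstein surface of $e^{2t}h$ bounds a compact convex set $N_t\subset\HH^3/\Gamma$ whose outward normal rays foliate its complement. The Epstein surface depends only locally on $h$ and on the projective structure of $X$. If $H$ is the sum of its principal curvatures, then
\[
W(h)=\vol N_t-\frac14\int_{\partial N_t}H+\pi\chi(X)t
\]
is independent of $t$. The \emph{renormalized volume} $V(X)$, also written $V(\Gamma)$, is the value of $W$ on the hyperbolic metric. We use Polyakov's formula and the first variation formula \cite{KrS,GMS,BBB}:
\begin{gather}
W(e^{2u}h)=W(h)-\frac14\int_X\bigl(|\nabla u|^2+2K_hu\bigr)\,dA_h,\label{pol}\\
dV(\mu)=\re\int_Xq\mu .\label{var}
\end{gather}
Here $K_h$ is the curvature and $\mu$ is a Beltrami differential. We also use three known bounds \cite{BC,BBB}. First, $V(\Gamma)$ is at most the volume of the convex core. Moreover, if all meridians have length at least $s$, then
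\begin{equation}\label{bounds}
V(X)\ge-C(s)g\qquad\text{and}\qquad\|q\|_\infty\le C(s).
\end{equation}

Formulas \eqref{nehari} and \eqref{var} suggest measuring a tangent vector $v=[\mu]$ by the dual norm
\[
\|v\|=\sup\Bigl\{\Bigl|\int_X\phi\mu\Bigr|:\|\phi\|_\infty\le1\Bigr\}.
\]
Let $d$ be the resulting distance on $\T$. Every representative satisfies $\|v\|\le\int|\mu|\,dA$. The harmonic representative satisfies $\int|\mu|\,dA\le3\|v\|$, because the Bergman projection has norm at most $3$ on bounded quadratic differentials. By the Cauchy--Schwarz inequality,
\begin{equation}\label{wp}
d\le C\sqrt g\,d_{WP}.
\end{equation}
A path in $\T$ can be realized by hyperbolic metrics on a fixed surface so that lengths at $x$ change at a logarithmic rate at most $|\mu(x)|$, where $\mu$ is the harmonic representative of the velocity. The mean value inequality in the universal cover gives
\begin{equation}\label{mean}
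|\mu(x)|\le\frac{C}{\min(\inj x,1)}\int_{B(x,1)}|\mu|\,dA .
\end{equation}

One particular deformation will be used often. Suppose $X$ contains an essential annulus of modulus $a\ge2$, with flat coordinate $\zeta\in\mathbf C/\mathbf Z$. Lengthening the annulus at unit rate is represented by $\mu=-\frac12\,d\bar\zeta/d\zeta$ on its central band of modulus $1$. By the Schwarz lemma, this band has area at most $C/a^2$. Thus \emph{the annulus can be lengthened indefinitely along a path of length at most $C/a$}. In particular $d$ is not complete.

\begin{lemma}
For every simple closed curve $\beta$, the function $\min(\ell_\beta,1)$ is $C$-Lipschitz for $d$. If $Z\notin\T$ is a point of the completion of $(\T,d)$, there is a marked noded surface such that every sequence converging to it in the augmented Teichm\"uller space converges to $Z$.
\end{lemma}

\begin{proof}
The first assertion follows by integrating \eqref{mean} along the geodesic $\beta$. For the second, take a path of finite length tending to $Z$, and let $\sigma$ be the set of curves whose lengths tend to $0$ along it. By the first assertion, all other curves have lengths bounded away from $0$. Simple geodesics disjoint from $\sigma$ avoid its collars, so by \eqref{mean} their lengths have finite positive limits. Hence the path converges in the augmented Teichm\"uller space. That space is the Weil--Petersson completion \cite{Mas,Wol2}, and \eqref{wp} finishes the proof.
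\end{proof}

The function $V$ has slope greater than $1/2$ everywhere in $\T$, but a descending path may run into a noded surface. The next theorem says that the descent can nevertheless be continued until a meridian is short. Fix $\ell_0\le1/4$; its value will be chosen in \S3.

\begin{theorem}
Suppose that all meridians of $X\in\T$ have length at least $\ell_0$. Then there is $X'\in\T$ whose shortest meridian has length in $[\ell_0,2\ell_0]$ and for which
\[
V(X')+\tfrac1{10}\,d(X,X')\le V(X)+1 .
\]
\end{theorem}

\begin{proof}
Let $U\subset\T$ be the set where all meridians have length at least $\ell_0$, and let $\bar U$ be its closure in the completion. By Lemma~1, \eqref{var} and \eqref{bounds}, $V$ has bounded slope on a uniform neighborhood of $U$. So it extends continuously to $\bar U$, and it is bounded below there. Ekeland's variational principle \cite{Ek} gives $Z\in\bar U$ with $V(Z)+\frac1{10}d(X,Z)\le V(X)$ and
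\begin{equation}\label{ek}
V(Y)\ge V(Z)-\tfrac1{10}\,d(Y,Z)\qquad(Y\in\bar U).
\end{equation}
If $Z$ is a limit of points of $U$ having a meridian of length at most $2\ell_0$, we are done. Suppose it is not. Then by Lemma~1 all points of $\T$ near $Z$ lie in $U$. If $Z\in\T$, then \eqref{ek} gives $\|q\|_\infty\le1/10$, contrary to \eqref{nehari}. So $Z$ corresponds to a noded surface, also denoted $Z$, whose pinched curves $\gamma_1,\dots,\gamma_k$ are not meridians. We shall find nearby surfaces that violate \eqref{nehari}. In the rest of the proof, implied constants may depend on $Z$.

\emph{Choice of the surfaces.} The bounded holomorphic quadratic differentials on the complement of the nodes form a finite-dimensional space. Choose finitely many smooth Beltrami differentials $\mu_i$, supported away from the nodes, with $\int|\mu_i|\,dA=1$ and $\|\phi\|_\infty\le2\max_i|\int\phi\mu_i|$ on that space. Choose disjoint coordinate discs at the nodes that miss the supports. Deform $Z$ by $\sum\xi_i\mu_i$ and open the $j$th node by the plumbing $zz'=e^{2\pi i\tau_j}$. This gives a holomorphic map $X(\xi,\tau)$ to $\T$, defined for small $\xi$ and $\im\tau_j>0$.

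Put $\tau=iy$ with $y$ real. As $\xi\to0$ and all $y_j\to\infty$, we have $X(\xi,iy)\to Z$, the hyperbolic metrics converge away from the nodes, and the length $\ell_j$ of $\gamma_j$ satisfies $\ell_jy_j\to\pi$ \cite{Wol}. On a region $|\xi|\le\xi_0$, $y_j\ge y_0$ sufficiently close to $Z$, consider
\[
G_\delta(\xi,y)=V(X(\xi,iy))-V(Z)+\tfrac15\,d(X(\xi,iy),Z)+|\xi|^2+\delta\sum_j\log(\delta y_j).
\]
By \eqref{ek} and Lemma~1, there is $b>0$ with
\[
G_\delta\ge|\xi|^2+\delta\sum_j\Bigl(\frac b{\delta y_j}+\log(\delta y_j)\Bigr).
\]
At $\xi=0$, $y_j=1/\delta$ we have $G_\delta=O(\delta)$, since lengthening the plumbing annuli leads to $Z$ along a path of length $O(\delta)$. So for small $\delta$ the function $G_\delta$ has an interior minimum, at which $|\xi|^2=O(\delta)$ and each $\delta y_j$ lies in a fixed compact subset of $(0,\infty)$. Call the corresponding surface $X_\delta$ and its Schwarzian $q_\delta$. The norms $\|q_\delta\|_\infty$ are bounded. Let $\delta\to0$ along a sequence for which $\delta y\to y^*$ and $q_\delta$ converges, away from the nodes, to a bounded differential $q_0$.

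\emph{Away from the nodes.} Minimality in the variables $\xi_i$, together with \eqref{var}, gives $|\int q_0\mu_i|\le1/5$. Hence $\|q_0\|_\infty\le2/5$.

\emph{In the collars.} Fix $j$ and write $\ell=\ell_j$. Represent the annular cover of $\gamma_j$ as the strip $|\im w|<\pi/2$ modulo $w\mapsto w+\ell$, with metric $|dw|/\cos(\im w)$. Write $q_\delta=q(w)\,dw^2$, let $\alpha$ be the constant Fourier coefficient of $q(w)$, and put $\eta=\pi/2-|\im w|$. The number $\alpha$ is bounded. Estimating the other coefficients on the lines $\eta=\ell$, where $q(w)=O(\ell^{-2})$, gives
\begin{equation}\label{four}
|q(w)-\alpha|\cos^2(\im w)=O\bigl((\eta/\ell)^2e^{-2\pi\eta/\ell}\bigr)\qquad(\eta\ge2\ell).
\end{equation}
We claim that $\alpha$ tends to a real number in $[-1/5,1/2)$.

Let $L$ be the complex translation length of $\gamma_j$ in the Schottky group. The plumbing annulus embeds in the quotient torus $\mathbf C/(2\pi i\mathbf Z+L\mathbf Z)$ of this element, and we take the branch of $L$ given by its core curve. Then $\omega=2\pi i/L$ is holomorphic in $(\xi,\tau)$, and comparison of moduli gives $\im\omega\ge\im\tau_j$. Apply the Julia--Carath\'eodory theorem to the self-map $z\mapsto\omega(0,zy^*)$ of the upper half-plane. It shows that $\omega(0,iy^*/\delta)/(i/\delta)$ has a finite real limit, which is at least $y_j^*$. By the Schwarz--Pick lemma, the limit is the same when $\omega$ is evaluated at $X_\delta$. Therefore
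\[
L/\ell\to r\quad\text{for some real }r>0 .
\]
In the coordinate $w$, the covering map to $\Omega$ has Schwarzian $q(w)-\frac12$. By \eqref{four}, the monodromy of $f''+\frac12(q-\frac12)f=0$ along $[0,\ell]$ has trace $2+(1-2\alpha)\ell^2/4+o(\ell^2)$. This trace is $\pm2\cosh(L/2)$. Thus $\alpha\to(1-r^2)/2<1/2$.

For the lower bound, note that the moduli $y_j$ of the plumbing annulus and $\pi/\ell$ of the annular cover are asymptotic. So on the central band of the former we have $\im w\to0$ and $dw/d\zeta=\pm\ell(1+o(1))$. It follows that
\[
\frac{\partial V}{\partial y_j}=-\frac{\ell^2}2\bigl(\re\alpha+o(1)\bigr),\qquad
\Bigl\|\frac\partial{\partial y_j}\Bigr\|\le\frac{\ell^2}2\bigl(1+o(1)\bigr).
\]
Decreasing $y_j$ decreases the logarithmic term of $G_\delta$, but cannot decrease $G_\delta$. Hence $\re\alpha\ge-1/5-o(1)$, which proves the claim.

By the claim and \eqref{four}, if $K$ is a large constant, the pointwise norm of $q_\delta$ on the regions $\eta\ge K\ell$ is eventually less than $1/2$. The rest of $X_\delta$ converges to a compact subset of $Z$ missing the nodes, where the norm is at most $2/5+o(1)$. This contradicts \eqref{nehari}.
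\end{proof}

\section{Cutting handles}

Suppose that a closed Riemann surface $X$ contains an essential annulus $\{1/R<|z|<R\}$ of modulus at least $2$. To \emph{cut} $X$ is to slit it along $|z|=1$ and close the two holes with the discs $|z|\le1$ and $|z|\ge1$. The centers $0$ and $\infty$ of these discs are the \emph{feet} of the cut. A \emph{dismantling} of $X$ is a finite sequence of operations that ends with the empty surface. Each operation either deforms one component along a path in its Teichm\"uller space, or cuts one component and discards any tori produced. The \emph{length} of the dismantling is the sum of the $d$-lengths of the paths. In genus $g$ there are at most $2g$ cuts, and at most $g$ of them are nonseparating. These notions make no reference to a Schottky group.

Cutting along a very short meridian raises the renormalized volume by a large amount (compare \cite{CGS}), so we add a correction term. Call an annulus in $\Omega/\Gamma$ \emph{round} if it lifts homeomorphically to a region that is bounded by two disjoint circles and separates the limit set. Put $M_0=\pi/\ell_0$ and
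\[
M(X)=\sup\sum_j(\md A_j-M_0),\qquad \hat V=V+2\pi^2M .
\]
The supremum is over finite, possibly empty, families of disjoint round annuli. Disjoint annuli homotopic to a geodesic of length $\ell$ have total modulus at most $\pi/\ell$. So $M=0$ if all meridians have length at least $\ell_0$, and $M\le3\pi g/s$ if $X$ has systole at least $s$.

The Epstein surfaces of $|dz/z|^2$ are tubes about a geodesic. A tube of radius $r$ and length $2\pi a$ contributes
\begin{equation}\label{tube}
2\pi^2a\sinh^2r-\pi^2a\cosh2r=-\pi^2a
\end{equation}
to $W$. For a Schottky group of rank one, with translation length $2\pi a$, we define $V$ using the flat metric. Then $V=-\pi^2a$ and $M\ge\max(a-M_0,0)$, so $\hat V\ge-\pi^2M_0$. For disconnected surfaces we add over the components.

\begin{lemma}
There is a universal choice of $\ell_0$ with the following property. If $X=\Omega/\Gamma$ has a meridian of length at most $2\ell_0$, then it can be cut to give a surface $X'$ whose components, tori included, have Schottky uniformizations with $\hat V(X')\le\hat V(X)+C$.
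\end{lemma}

\begin{proof}
Among the meridians of length at most $2\ell_0$, choose a separating one if there is one. Its collar lifts to an annulus in $\Omega$, which we may assume separates two limit points $0$ and $\infty$. By Teichm\"uller's module theorem, after rescaling, this annulus contains $\{1/R<|z|<R\}$, where $R\to\infty$ as $\ell_0\to0$. Cut $X$ there.

The translates of the plane spanned by the unit circle are disjoint. Slit $\HH^3/\Gamma$ along the image of this plane and attach two half-spaces. The result consists of one or two convex cocompact handlebodies with conformal boundary $X'$. The functions $z_1=z$ and $z_2=1/z$ are projective coordinates at the feet.

Let $h_\infty$ be the complete hyperbolic metric on $X'$ minus the feet. The circle $|z_i|=1$ has $h_\infty$-length at most $2\pi/\log R$, so it lies deep in the cusp neighborhood bounded by the horocycle of length $1$. The function $z_i$ is univalent on this neighborhood, and has no pole there because $0$ and $\infty$ are limit points. By Koebe's distortion theorem there is $r_i$ such that the neighborhood contains $0<|z_i|<2r_i$, and such that $\log(h_\infty/|dz_i/z_i|^2)$ is universally bounded in $C^1$ on the cylinder $r_i/2\le|z_i|\le r_i$. Fix $\ell_0$ so small that $r_i>1000$ always. Put
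\[
D_i=\{|z_i|<r_i\},\qquad E_i=\{|z_i|\le r_i/1000\}.
\]
Then $X'\setminus(E_1\cup E_2)=X\setminus\bar A$ for a round annulus $A$. Let $a$ be its modulus. It suffices to prove
\begin{equation}\label{two}
M(X')\le M(X)-a+C,\qquad V(X')\le V(X)+2\pi^2a+C .
\end{equation}

\emph{The first inequality.} Take disjoint round annuli in $X'$, each of modulus greater than $M_0$. Work in the coordinate $z=z_i/r_i$, and consider a lift of one of them that meets $E_i$. The concentric circles foliating this lift separate the limit set, so none is contained in $|z|<2$. Two such circles that both meet $|z|\le r$ therefore bound an annulus of modulus at most $2\pi/\log(2/r)$.

Taking $r=1/1000$, we see that the circles meeting $E_i$ fill an annulus of modulus less than $1$. Taking $r=1/30$, we see that at most one boundary circle of the lift meets $|z|\le1/30$. So the lift covers more than a third of that disc, and there are at most two such lifts for each $i$. After deleting at most four subannuli of modulus less than $1$, we obtain disjoint round annuli in $X\setminus A$. Adding $A$ to this family proves the first inequality.

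\emph{The second inequality.} Define a metric $h$ on $X$ to be $h_\infty$ outside the $D_i$ and $|dz_i/z_i|^2$ for $|z_i|\le r_i/2$, interpolating with a fixed cutoff function. Its area exceeds the hyperbolic area of $X$ by at most $4\pi^2a+C$. Apply \eqref{pol} to the hyperbolic metric and use $2u\le e^{2u}-1$. This gives
\[
W(h)\le V(X)+\pi^2a+C .
\]
Define $h'$ on $X'$ to be $h$ outside the $E_i$, and a fixed smooth rotationally symmetric cap on each $E_i$. For large $t$, the convex sets $N_t$ for $h$ and $h'$ agree, except that a tube is replaced by two caps whose shape depends only on $t$. By \eqref{tube}, $W(h')-W(h)-\pi^2a$ is a universal constant.

It remains to show that $V(X')\le W(h')+C$. On each component of $X'$ write $h'=e^{2w}h_0$, with $h_0$ hyperbolic or flat. On hyperbolic components the Schwarz lemma gives $w\ge0$ outside the $D_i$. It also gives $w\ge-C$ on the $D_i$, which have bounded $h_0$-area. So by \eqref{pol} it is enough to show that
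\[
\int|\nabla w|^2\le C .
\]
The contribution of $D_i$ is bounded by Koebe's theorem, since $|z_i|<2r_i$ is embedded.

Outside the $D_i$ we compute in the metric $h_\infty$. A very short loop there that is essential in the punctured surface but trivial in $X'$ would lie in the collar of a geodesic enclosing both feet. That collar would be an annulus of large modulus in $X$ about a separating meridian. This can occur only for a nonseparating cut, and then our choice of meridian excludes it. Hence the map from the universal cover of the punctured surface to that of $X'$ is univalent on balls of definite radius about the points in question. Koebe's theorem now gives $|\nabla w|\le C$. This settles the case of a torus, where the area is at most $4\pi$.

On a hyperbolic component, write $h_\infty=e^{2w}h_0$ on the whole punctured surface. Then $w>0$, and
\begin{equation}\label{w}
\Delta w=1-e^{-2w},\qquad\int(1-e^{-2w})\,dA_{h_\infty}\le4\pi ,
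\end{equation}
the second by the Gauss--Bonnet theorem. Since $0\le\Delta w\le2w$, Harnack's inequality and the interior gradient estimate in the universal cover give $|\nabla w|\le Cw$. Thus outside the $D_i$ we have $|\nabla w|^2\le C\min(w,1)^2\le C(1-e^{-2w})$, and \eqref{w} completes the proof.
\end{proof}

\begin{theorem}
If $X=\Omega/\Gamma$ has genus $g\ge2$ and systole at least $s$, then $X$ has a dismantling of length at most $10V(\Gamma)+C(s)g$.
\end{theorem}

\begin{proof}
Take any remaining component. If it has a meridian of length at most $2\ell_0$, apply Lemma~2 and discard the tori. If not, first apply Theorem~1, noting that $M=0$ at both ends of the deformation. The process ends after at most $2g$ cuts. A deformation of length $D$ lowers $\hat V$ by at least $D/10-C$. Each cut, and each removal of a torus, raises it by at most $C$. Initially $\hat V\le V(\Gamma)+C(s)g$, and at the end $\hat V=0$.
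\end{proof}

\section{Counting surfaces}

Read backwards, a dismantling is a recipe for building a surface. We show that the recipe can be written down with a bounded number of symbols per unit of length and per cut, together with a pairing of the feet of the nonseparating cuts.

\begin{theorem}
The surfaces of genus $g$ and systole at least $s$ that have a dismantling of length at most $D$ lie in a closed subset of moduli space of Weil--Petersson volume at most $C(s)^g\,g^g\,e^{CD}$.
\end{theorem}

The proof occupies this section. The intermediate surfaces may have very short geodesics, so we first collapse their thin parts. Fix a small universal $\epsilon$. For a closed hyperbolic surface $Y$, let $\hd$ be the path pseudometric in which each component of $\{\inj\le\epsilon\}$ is collapsed to a point, and write $\hB$ for its balls. We take $\epsilon$ so small that distinct components of $\{\inj\le2\epsilon\}$ are more than $1000$ apart. The areas of the balls $\hB(x,r)$, for $1/4\le r\le100$, lie between two positive constants. Hence there is a universal $\kappa$ such that a $\frac12$-separated set has at most $e^{\kappa(r+1)}$ points in any ball $\hB(x,r)$.

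We divide a dismantling of $X$, of length at most $D$, into finitely many \emph{moves} $X=Y_0\to Y_1\to\dots\to Y_N=\emptyset$. Each move $Y\to Y'$ comes with a measure $m$ on $Y$ and an embedding $\iota$ of an open subset of $Y$ into $Y'$, with the following property.

\begin{itemize}
\item[(A)] If $\theta=m(\hB(x,100))<1$, then $\iota$ is defined on $\hB(x,90)$. At the points of this ball where $\inj\ge\epsilon/10$, it changes lengths by a factor between $e^{-\theta}$ and $e^{\theta}$.
\end{itemize}

For a deformation, divide the path into short intervals. On each, let $\iota$ be the identity and put $m=C\int|\mu_t|\,dA_t\,dt$, where $\mu_t$ is the harmonic velocity. Then (A) follows from \eqref{mean}, and we may make the mass of each move as small as we please.

Before a cut, we first lengthen the annulus. This does not change the result of the cut, and adds at most $C$ to the length. Lengthen it so much that, where $\inj\ge\epsilon/100$ and on all the other collars, the hyperbolic metric agrees up to a factor $e^{1/g}$ with the complete metric $h_\infty$ on the cut surface punctured at the feet. Let $\iota$ be the conformal inclusion of the complement of the central circle and of the discarded parts. Let $m$ be the sum of a unit mass on that circle, the measure $C\,dA$ on the discarded parts, and the measure $C(1-e^{-2w}+1/g)\,dA_{h_\infty}$ on the rest. Here $w$ is as in \eqref{w}, and vanishes on untouched components. The total mass is at most $C$. Harnack's inequality bounds $\min(w,1)$, at a point where $\inj\ge\epsilon/10$, by a constant times the integral of $1-e^{-2w}$ over the unit ball. This gives (A).

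Altogether, the measures $m_k$ of the moves have total mass at most $C(D+g)$.

\begin{lemma}
There is $c_0>0$ with the following property. Let $x_j\in Y_j$ have $\inj x_j\ge\epsilon/2$, put $x_{k+1}=\iota_k(x_k)$, and suppose that
\[
\sum_{j\le k<l}m_k(\hB(x_k,100))\le c_0 .
\]
Then the composite map to $Y_l$ is defined on $\hB(x_j,20)$, changes $\hd$-distances from $x_j$ there by at most $1/10$, and has image containing $\hB(x_l,19)$. It changes $\min(\inj x_j,\epsilon)$ by a factor less than $2$.
\end{lemma}

\begin{proof}
Let $P$ be the part of $\hB(x_j,50)$ where $\inj\ge\epsilon/4$. We show by induction on $l$ that the composite embeds $\hB(x_j,50)$ in $\hB(x_l,51)$, and that on $P$ it changes both lengths and $\min(\inj,2\epsilon)$ by at most the exponential of the sum.

For lengths, the inductive step is (A). The statement on the injectivity radius follows, since a radius less than $3\epsilon$ is half the length of the shortest loop that is essential in the surrounding $10\epsilon$-ball.

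The rest of $\hB(x_j,50)$ is empty or a single annulus. Its boundary curves remain short and essential, so its image lies in a single thin component. Thus a point can enter or leave the thin part only if $e^{-c_0}\epsilon\le\inj\le e^{c_0}\epsilon$. In a collar, $\sinh(\inj)=\sinh(\ell/2)\cosh r$ at distance $r$ from the core. So such points form at most two sets, each of diameter at most $C(\epsilon+\sqrt{c_0})$.

Mapping paths forward, and lifting paths back, now shows that distances from $x_j$ change by at most $C(\epsilon+\sqrt{c_0})$ and that the image contains the stated ball. For small $\epsilon$ and $c_0$ this closes the induction and proves the lemma.
\end{proof}

We make the mass of each deformation move less than $c_0$. We also need a cruder property that holds even near a cut. If a separating cut discards exactly one side, extend $\iota$ by sending that side to the remaining foot. On every component that is not discarded entirely, the following then holds for points with $\inj\ge\epsilon/2$.

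\begin{itemize}
\item[(B)] Two points at $\hd$-distance at most $3$ are sent either within distance $C$ of each other, or each within distance $C$ of a foot. At most $C$ points of a $\frac12$-separated set are sent into any unit ball.
\end{itemize}

For deformations this follows from Lemma~3. For a cut, $\iota$ is $2$-Lipschitz on the thick part, because $w\ge0$. A thin annulus whose core stays essential is sent to a set of bounded $\hd$-diameter. Any other thin annulus, and each half of the one being cut, is sent into a disc with short boundary, which has bounded diameter. This proves the first statement. The second follows by comparing areas, since by \eqref{w} the total loss of area is bounded.

\begin{proof}[Proof of Theorem 3]
\emph{A moving net.} We construct a $1$-dense subset $S_k$ of each $(Y_k,\hd)$. Let $S_0$ be a maximal $1$-separated set of points with $\inj\ge\epsilon$. In the $k$th move, each $x\in S_k$ receives the charge
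\[
e_k(x)=\int e^{-2\kappa\hd(x,y)}\,dm_k(y).
\]
It \emph{dies} if its accumulated charge exceeds $c_1=c_0e^{-200\kappa}$. Otherwise it is carried to $Y_{k+1}$ by $\iota_k$, and we regard it as the same point. We complete the survivors to $S_{k+1}$ by adding new uncharged points with $\inj\ge\epsilon$, each at distance at least $1$ from all points already present, for as long as possible.

Lemma~3 applies throughout the life of each point. In particular $S_k$ is $\frac12$-separated, so $\sum_xe_k(x)\le Cm_k(Y_k)$. Every point eventually dies. Hence the total number of points is
\[
n\le C(D+g).
\]

\emph{A graph.} Join these $n$ points by three kinds of edges.
\begin{enumerate}
\item If $x$ dies in the $k$th move, join it to a point of $S_{k+1}$ within distance $1$ of $\iota_k(x)$, called its \emph{heir}. If its component is discarded entirely, that component has genus two and carries at most $C$ points. We then make one of these the heir of the others.
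\item For each cut with two remaining feet, join two points of $S_{k+1}$, one within distance $1$ of each foot.
\item Join $x$ and $y$ if they lie in some $S_k$ at distance at most $3$. The largest such $k$ is the \emph{time} of the edge.
\end{enumerate}

The graph has bounded degree. Indeed, fix $x$. A neighbor $y$ of the third kind stays within distance $4$ of $x$ while both are alive. At most $C$ such neighbors are alive at any one time, in particular at the first and last times of $x$. Each of the others accumulates a charge greater than $c_1$ in moves that $x$ survives, and in these moves $e_k(y)\le e^{8\kappa}e_k(x)$. Since $x$ accumulates at most $c_1$, there are at most $C$ of them. Next, by (B), $x$ becomes the heir of at most $C$ points when it is created. In a move that $x$ survives, Lemma~3 shows that it is far from the feet and can become the heir only of neighbors of the third kind. This proves the bound.

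The edges of the first kind form a forest, with one tree for each component that is discarded entirely. The edges of the second kind that come from separating cuts join these trees into a spanning tree, as one sees by induction from the last move backwards. At most $g$ edges of the second kind remain.

Finally, the ends of an edge of time $k$ are joined by a path of at most $C$ edges, each of which is of the first or second kind or has time greater than $k$. To see this, replace each end by its heir if it dies in the $k$th move, and use (B) and the $1$-density of $S_{k+1}$.

\emph{The count.} Number the edges at each vertex. The graph, with this numbering and with the subset $S_0$ marked, is determined by the following data.
\begin{itemize}
\item The spanning tree, with its numbering and marking. There are at most $C^n$ possibilities.
\item The ends of the remaining edges of the second kind, and their pairing. There are at most $C^n(2g)^g$ possibilities.
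\item For each end of an edge of the third kind, the sequence of edge numbers along the path just described, and the number of the edge at its other end. There are at most $C^n$ possibilities.
\end{itemize}
The edges of the third kind are recovered from these data by downward induction on their time; the times themselves need not be recorded. So at most $e^{C(D+g)}g^g$ graphs occur.

Since $X$ has systole at least $s$, it has a geodesic triangulation whose edge lengths lie between $1/C(s)$ and $1$ and whose angles are bounded below. For instance, take a Delaunay triangulation of a maximal $\frac1{10}\min(s,1)$-separated set. Assign each vertex to a point of $S_0$ within $\hd$-distance $1$. Each point of $S_0$ receives at most $C(s)$ vertices, and adjacent vertices are assigned to points at bounded distance in the graph. As $|S_0|\le Cg$, the graph leaves at most $C(s)^g$ possibilities for the cyclically ordered lists of neighbors of the vertices. These lists determine the triangulation. Surfaces with the same triangulation are $C(s)$-bilipschitz. Our surfaces therefore lie in at most $C(s)^gg^ge^{CD}$ closed Teichm\"uller balls of radius $C(s)$.

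\emph{The volume of a ball.} Put $p=6g-6$. The Bers embedding based at any point lies between the balls of radii $1/2$ and $3/2$ in a normed space of real dimension $p$, and the Teichm\"uller metric is the Kobayashi metric. So a Teichm\"uller ball of some universal radius $r_0$ is uniformly bilipschitz to a subset of this normed space. It can thus be covered by $(C/\delta)^p$ Teichm\"uller balls of radius $\delta\le r_0$.

Each of these lies in a Weil--Petersson ball of radius $C\delta\sqrt g$. The Euclidean unit ball of dimension $p$ has volume at most $(C/\sqrt p)^p$, so letting $\delta\to0$ bounds the volume of the $r_0$-ball by $C^g$. Iterating the covering with $\delta=r_0/2$ covers a ball of radius $C(s)$ by $C(s)^g$ balls of radius $r_0$. The theorem follows.
\end{proof}

\section{The uniformizations of a random surface}

Give the moduli space of genus $g$ the probability measure proportional to Weil--Petersson volume. Its total volume is at least $c^gg^{2g}$ \cite{ST}. For small $s$ and large $g$, the probability that the systole is less than $s$ is at most $Cs^2$ \cite{Mir}.

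We need three facts about a Schottky group $\Gamma$ of rank $g$. Let $V_C(\Gamma)$ be the volume of its convex core, $\dim\Lambda(\Gamma)$ the Hausdorff dimension of its limit set, and $\lambda_0$ the bottom of the spectrum of $\HH^3/\Gamma$. Canary \cite{Can} proved that $\lambda_0\le Cg/V_C(\Gamma)$. By Sullivan \cite{Sul}, $\lambda_0=\dim\Lambda\,(2-\dim\Lambda)$ if $\dim\Lambda\ge1$, and $\lambda_0=1$ otherwise. Doyle \cite{Doyle} proved that for classical groups $\dim\Lambda$ is bounded by a constant less than $2$, independent of the rank. We can now prove the main result.

\begin{theorem}
There are constants $c,C>0$ such that the following holds with probability tending to $1$ as $g\to\infty$. Every Schottky group $\Gamma$ that uniformizes a random surface of genus $g$ satisfies
\[
V_C(\Gamma)\ge V(\Gamma)\ge cg\log g\qquad\text{and}\qquad\dim\Lambda(\Gamma)\ge2-\frac C{\log g},
\]
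and none of these groups is classical. In particular, for every sufficiently large $g$, a nonempty open set of surfaces of genus $g$ have no classical Schottky uniformization.
\end{theorem}

\begin{proof}
Fix $s$. By Theorems~2 and~3, the surfaces of systole at least $s$ that have a uniformization with $V(\Gamma)\le cg\log g$ lie in a closed set of probability at most
\[
C(s)^g\,g^{-g}\,e^{10Ccg\log g}.
\]
Choose $c$ so that $10Cc\le1/2$; this choice does not depend on $s$. Then the bound tends to $0$ as $g\to\infty$. Letting $s\to0$ afterwards proves the volume estimate. For fixed small $s$ and large $g$, the estimate holds on the nonempty open set of surfaces that have systole greater than $s$ and lie outside the closed set above.

Wherever the volume estimate holds, Canary's inequality gives $\lambda_0\le C/\log g$. For large $g$, Sullivan's formula then gives $\dim\Lambda>1$ and $2-\dim\Lambda\le C/\log g$. Doyle's theorem shows that $\Gamma$ is not classical.
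\end{proof}

Cavendish and Parlier \cite{CP} showed that, for large $g$, the Weil--Petersson diameter of moduli space lies between $c\sqrt g$ and $C\sqrt g\log g$. Our estimates show that their upper bound gives the true order.

\begin{corollary}
For large $g$, the Weil--Petersson diameter of the moduli space of genus $g$ is at least $c\sqrt g\log g$.
\end{corollary}

\begin{proof}
Let $X_0$ be the double of a connected bordered surface made of $g-1$ pairs of pants with all cuffs of length $1$. Its systole is bounded below. It is uniformized by a Fuchsian Schottky group, for which $V\le V_C=0$. By Theorem~2 it has a dismantling of length at most $Cg$. Any surface $X$ therefore has a dismantling of length at most $d(X,X_0)+Cg$. By Theorem~3, some $X$ of systole at least a fixed small $s$ has no dismantling shorter than $cg\log g$. Now apply \eqref{wp}.
\end{proof}

The proof of Theorem~4 is a counting argument. It exhibits no particular surface, and it says nothing about small genus. It would be interesting to find an explicit surface with no classical uniformization, and to decide whether one exists in genus two.

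\end{document}
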